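# Sharpness of the phase transition for Boolean percolation and weight-dependent random connection models

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that Poisson Boolean percolation in $\mathbb R^d$, $d\ge 2$, is subcritically sharp for every radius distribution with a finite $d$-th moment. More generally, in every weight-dependent random connection model the annulus-crossing threshold is either zero or equal to the percolation threshold. In the second case, supercritical percolation survives restriction to a slab together with truncation of the weights and edge lengths. For a class of models that includes the Boolean model, we deduce that a second moment condition gives a finite mean cluster size throughout the subcritical phase. An example shows that finiteness of all moments of the degree kernel does not by itself imply this last property.

## 1. Introduction

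### 1.1 The model

Fix $d\ge2$. Let $\varphi:[0,\infty)\times(0,1]^2\to[0,1]$ be measurable, symmetric in its last two arguments, and non-increasing in each of its three arguments. The vertices of the *weight-dependent random connection model* $\xi_t$ [GHMM, JJL] form a Poisson process on $\mathbb R^d\times(0,1]$ with intensity $t\,dx\,du$. Vertices $(x,u)$ and $(y,v)$ are joined independently with probability $\varphi(|x-y|,u,v)$. We call $u$ the *mark*; a small mark means a large weight. Geometric statements about vertices refer to their locations.

The *Boolean model* with radius law $\mu$ is the case $\varphi(s,u,v)=\mathbf 1\{s\le r(u)+r(v)\}$, where $r$ is the non-increasing quantile function of $\mu$.

Write $B(x,R)$ for the closed Euclidean ball and $B_R=B(0,R)$. Define
$$A(R)=\{\text{a path joins }B_R\text{ to }B_{2R}^c\},\qquad L(R,s)=\{\text{an edge longer than }s\text{ has an endpoint in }B_R\}.$$
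Let $\bar c(t)$ be the mean size of the cluster of a vertex added at the origin with a uniform mark. We consider four thresholds.

- $t_c$ is the infimum of the $t$ for which $\xi_t$ percolates, that is, has an infinite cluster with positive probability.
- $\hat t_c$ is the supremum of the $t\ge0$ for which $\mathbb P_t(A(R))\to0$ as $R\to\infty$.
- $t_T^{(1)}$ is the supremum of the $t\ge0$ for which $\bar c(t)<\infty$.
- $t_{\rm slab}$ is the infimum of the $t$ for which, for some $M<\infty$, there is percolation using only locations in $\mathbb R^2\times[-M,M]^{d-2}$, marks at least $1/M$, and edges of length at most $M$.

Clearly $\hat t_c\le t_c\le t_{\rm slab}$ and $t_T^{(1)}\le t_c$. With heavy-tailed weights, exponential decay fails at every intensity, and *subcritical sharpness* means $\hat t_c=t_c$. Below $\hat t_c$, renormalization describes the clusters in detail [Go, GT, JJL].

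### 1.2 Previous results

For the Boolean model, $\hat t_c>0$ if and only if $\int r^d\,d\mu<\infty$ [Go, GT]; otherwise all of space is covered. The equality $\hat t_c=t_c$ was known in the following cases:

- bounded radii [MR, Z];
- $d=2$, by Ahlberg, Tassion and Teixeira [ATT];
- $\int r^{5d-3}\,d\mu<\infty$, by Duminil-Copin, Raoufi and Tassion [DRT];
- pure power laws whose exponent avoids an unspecified countable set, by Dembin and Tassion [DT].

Dembin and Tassion also proved $t_c=t_{\rm slab}$ for the Boolean model.

For marked random connection models, put $d_\varphi(u,v)=\int\varphi(|x|,u,v)\,dx$. Caicedo and Dickson [CD] proved $t_T^{(1)}=t_c$ for bounded $d_\varphi$, under an irreducibility assumption. Chebunin and Last [CL] proved it under weaker uniform conditions, such as $\operatorname{ess\,sup}_u\int d_\varphi(u,v)^2dv<\infty$. These conditions force bounded expected degrees, and [CL] poses the problem of weakening them. Caicedo and Kolesnikov [CK] allow unbounded expected degrees, assuming a geometric condition and exponential moments of all orders.

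Jacob, Jahnel and Lüchtrath [JJL] showed that $\hat t_c>0$ is equivalent to the absence of long edges:
$$\mathbb P_1(L(R,R))\to0\quad\text{as }R\to\infty.\tag{NL}$$
They ask whether $0<\hat t_c<t_c$ is possible.

### 1.3 New results

Our main theorem answers this question for all weight-dependent random connection models in dimension $d\ge2$.

**Theorem A.** *If* (NL) *holds, then $\hat t_c=t_c=t_{\rm slab}$. In particular, $\hat t_c\in\{0,t_c\}$ for every $\varphi$.*

**Corollary B.** *Consider the Boolean model with a radius law $\mu$ on $(0,\infty)$ satisfying $\int r^d\,d\mu<\infty$.*

1. *For $t<t_c$, the probability that the union of the balls connects $\partial B_R$ to $\partial B_{2R}$ tends to $0$.*
2. *Let $0<t<t_c$ and $s>0$. Let $D$, $V$ and $N$ be the diameter, the volume and the number of balls of the occupied component of the origin. Each of $\mathbb E D^s$, $\mathbb E V^{s/d}$ and $\mathbb E N^{s/d}$ is finite if and only if $\int r^{d+s}\,d\mu<\infty$.*
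3. *If $\mu_k\to\mu$ weakly and $\int r^d\,d\mu_k\to\int r^d\,d\mu$, then $t_c(\mu_k)\to t_c(\mu)$.*

Part 3 shows that the exceptional set in [DT], which is a set of discontinuities of $t_c$, is empty.

The next two theorems concern the problem from [CL].

**Theorem C.** *Suppose that $\varphi(s,u,v)\le(\omega(u)\omega(v)s^{-d})^\alpha$ for some $\alpha>2$ and some non-negative $\omega\in L^2((0,1])$. Then* (NL) *holds and $t_T^{(1)}=t_c$.*

This covers the Boolean model with $\int r^{2d}\,d\mu<\infty$, which is the optimal condition. It also covers scale-free percolation, $\varphi=1-\exp(-(\omega(u)\omega(v)s^{-d})^\alpha)$, when $\alpha>2$ and the degrees have finite variance.

**Theorem D.** *There is a $\varphi$ satisfying* (NL)*, with $d_\varphi\in L^p((0,1]^2)$ for every $p<\infty$, for which $0<t_T^{(1)}<t_c$.*

So the uniform condition in [CL] cannot be replaced by finiteness of moments of $d_\varphi$.

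We make no claim about the critical point itself. Isotropy and monotonicity of $\varphi$ are both used in the proof of Theorem A.

### 1.4 Outline

Vertices of mark about $u$ have spacing $u^{-1/d}$. The main step shows that, for $t<t_{\rm slab}$, the graph of vertices with marks at least $u$ has correlation length $O(u^{-1/d})$, uniformly in $u$.

Suppose this fails. We remove the heaviest vertices one dyadic layer at a time, raising the intensity very slightly at each step, until long crossings disappear. At that point long paths must contain many vertices of the last layer or of heavier ones. A new two-sided form of Menshikov's pivotal argument [Me] (Lemma 4.2) shows that each such vertex has a fair chance of connecting much further. Separated sets of these vertices can then serve as seeds in a Grimmett–Marstrand exploration [GM]. The seeds have no symmetry, so we steer them by a spiral deformation of space.

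Section 3 adapts Gouéré's renormalization [Go]. Comparing truncation levels and using heavy vertices as seeds are ideas from [DT]. The choice of a scale at which the one-arm probability is nearly constant is in the spirit of [DKT].

## 2. Preliminaries

### 2.1 Standard tools

We use the Mecke formula, the Harris–FKG inequality and ergodicity; see [LP, HHLM, CL]. Deterministic vertices that are *added* to a model receive independent edges. For a finite vertex set $C$, let $\bar\varphi(C,z)$ be the probability that $z$ has no edge to $C$. We also use the following two facts.

**Markov property** ([HHLM, Lemma 3.3]; it also follows from the Mecke formula). Add finitely many vertices to a random connection model with intensity measure $\nu$, and let $C$ be the union of their clusters. Given the graph $C$, if it is finite, the remaining graph is a random connection model with intensity measure $\bar\varphi(C,z)\nu(dz)$.

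**Deformation.** Construct the edges from independent uniform variables attached to pairs of vertices. If these variables are kept, no edge is destroyed by lowering marks or by applying an injective $1$-Lipschitz map to the locations.

**Lemma 2.1.** *If $\mathbb P_t(L(MR,R))\to0$ for one pair $t,M>0$, then this holds for all such pairs. In that case, as $R\to\infty$,*
$$\psi(R):=R^d\int_{|x|>R}\iint_{[R^{-d}/2,\,1]^2}\varphi(|x|,u,v)\,du\,dv\,dx\longrightarrow0 .$$

*Proof.* Covering a ball by smaller balls changes $M$. To pass from $t$ to $kt$, colour the vertices uniformly with $2k$ colours. Every edge lies in a subgraph spanned by two colours, and each such subgraph has intensity $t$. This proves the first claim.

Now take $t=1$ and put $p=\mathbb P(L(R/2,R))$, $u_0=R^{-d}/2$ and $D(u)=\int_{|x|>R}\int_0^1\varphi(|x|,u,v)\,dv\,dx$. With a fixed probability $c>0$, the ball $B_{R/2}$ contains a vertex of mark below $u_0$. Its neighbours at distance greater than $R$ lie outside $B_{R/2}$. Hence $p\ge c(1-e^{-D(u_0)})$, so $D\le1$ on $[u_0,1]$ for large $R$.

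Let $Z$ count the edges longer than $R$ with an endpoint in $B_{R/2}$ and both marks at least $u_0$. By the Mecke formula, $\mathbb EZ=|B_{1/2}|\psi(R)<\infty$ and $\mathbb EZ^2\le(\mathbb EZ)^2+3\mathbb EZ$. Thus $p\ge \mathbb EZ/(\mathbb EZ+3)$, and $\mathbb EZ\to0$. ∎

Since $L(R,3R)\subset A(R)$, the lemma shows that $\hat t_c=0$ when (NL) fails. We assume (NL) until the end of Section 7.

### 2.2 Rescaled models

For $u\in(0,1]$, delete the vertices of mark less than $u/2$ and apply the map $(x,w)\mapsto(u^{1/d}x,w/u)$. We call the result the *$u$-model*. It has intensity $t$ on $\mathbb R^d\times[1/2,1/u]$ and a monotone isotropic connection function $\varphi_u$.

Put $\bar\psi(s)=\sup_{r\ge s}\psi(r)$. A change of variables gives
$$\int_{|x|>s}\iint\varphi_u(|x|,v,w)\,dv\,dw\,dx\le\bar\psi(s)s^{-d},\qquad s\ge1 .$$
Fix $0<t_0<T<\infty$. For $t\le T$ and $s\ge 1$, every $u$-model satisfies
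$$\mathbb P(L(R,s))\le C\bar\psi(s)(R/s)^d,\qquad \mathbb P\big(\text{an added vertex of mark}\ge1\text{ has an edge longer than }s\big)\le C\bar\psi(s)s^{-d}.\tag{2.1}$$
For the second bound, compare the added vertex with one whose mark is uniform on $[1/2,1]$.

**Conventions.** Sections 3, 5 and 6 and Proposition 7.1 concern a $u$-model with $t\in[t_0,T]$. Constants, $o(1)$ terms and the meaning of "large" may depend on $d,\varphi,t_0,T$ and on parameters declared fixed. They never depend on $u$ or $t$. "With high probability" (w.h.p.) means with probability $1-o(1)$. We write
$$a_{t,w}(R)=\mathbb P_t(\text{a path with all marks}\ge w\text{ joins }B_R\text{ to }B_{2R}^c).$$

## 3. Renormalization with defects

Let $s>0$ and $w\in[1/2,\infty]$. An *$s$-walk* is a finite sequence of vertices in which consecutive terms are adjacent or at distance at most $s$. A step between non-adjacent vertices is a *jump*. A *defect* is a term that has mark less than $w$ or is an endpoint of a jump. A set is *$s$-separated* if its points have mutual distances at least $s$. The *cost* of a walk is the largest size of an $s$-separated set of its defects.

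Let $b(R,m)$ be the probability that an $s$-walk of cost less than $m$ joins $B_R$ to $B_{2R}^c$. In particular $b(R,1)=a_{t,w}(R)$. There is a constant $C_1=C_1(d)\ge1$ such that
$$b(20R,m')\le C_1\,b(R,m)^2+\mathbb P(L(40R,R))\tag{3.1}$$
whenever $m'=m=1$, or $m'=2m$ and $s\le R$.

To prove this, take $R/2$-nets of bounded size on the spheres of radii $22R$, $29R$ and $36R$. Suppose that $L(40R,R)$ fails. A walk counted on the left then has steps of length at most $R$ until it leaves $B_{40R}$. So each net has a point $x$ such that a sub-walk joins $B(x,R)$ to $B(x,2R)^c$ inside $B(x,3R)$. The three balls $B(x,3R)$ have mutual distances at least $R$. Hence at least two of the three sub-walks have cost less than $m$. Independence and a union bound give (3.1).

Set $\eta_0=1/(2C_1)$. The argument without defects also applies to the original model, and gives:
$$\text{if }\mathbb P_t(A(R_0))\le\eta_0\text{ and }\sup_{R\ge R_0}\mathbb P_t(L(40R,R))\le\eta_0/2,\text{ then }\xi_t\text{ does not percolate.}\tag{3.2}$$
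Indeed, $\mathbb P_t(A(20^jR_0))\le\eta_0$ for all $j$, whereas percolation and ergodicity would force $\mathbb P_t(A(R))\to1$.

**Lemma 3.1.** *Fix $M\ge1$. Suppose that $a_{t,w}(\ell)\le\eta_0$ and $\ell\le s\le R$. With probability tending to $1$ as $\min(\ell,R/s)\to\infty$, every $s$-walk that starts in $B_{MR}$ and has endpoints at distance at least $R/M$ has cost at least $(R/s)^{1/5}$. In particular, $a_{t,w}(R)\to0$ as $\min(\ell,R/\ell)\to\infty$. Both limits are uniform in $w$.*

*Proof.* Let $R_j=20^j\ell$ and $m_0=1$. Put $m_{j+1}=m_j$ if $R_j<s$, and $m_{j+1}=2m_j$ otherwise. By (3.1) and (2.1), the numbers $b_j=b(R_j,m_j)$ satisfy $b_{j+1}\le C_1b_j^2+C\bar\psi(\ell)$. For large $\ell$, induction gives $b_j\le\eta_0$, and then $b_j\le2^{-j}+2C\bar\psi(\ell)$.

Take the largest $j$ with $R_j\le R/(4M)$, and cover $B_{MR}$ by boundedly many balls of radius $R_j$. Outside an event of probability $O(b_j)$, every walk in question has cost at least $m_j\ge c(R/s)^{\log2/\log20}$. Finally, $\log 2/\log 20>1/5$. ∎

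## 4. A two-sided Menshikov inequality

In this section we consider any random connection model with a finite diffuse intensity measure $\nu$. A bounded function $g\ge0$ of the graph is *decreasing* if deleting a Poisson vertex, together with its edges, never lowers it.

Add two vertices $z,z'$. Let $I$ be the event that they are joined by a path with at least one interior vertex, and put $\tau(z,z')=\mathbb P(I)$. Let $I\circ I$ be the event that there are two such paths with disjoint interiors. We need a weighted form of the van den Berg–Kesten inequality, which we prove by their splitting method [BK].

**Lemma 4.1.** *If $g$ is decreasing, then $\mathbb E[g;I\circ I]\le\mathbb P(I)\,\mathbb E[g;I]$.*

*Proof.* For $p\in[0,1]$, take vertices of colours $0,1,2$ with intensities $(1-p)\nu$, $p\nu$, $p\nu$. Let $J$ be the indicator that there are two paths as above with disjoint interiors, the first using colours $0,1$ and the second using colours $0,2$. Evaluate $g$ on the graph of colours $0,2$. Then $\mathbb E[gJ]$ equals the left side of the claim at $p=0$ and the right side at $p=1$.

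Add a vertex $y$ with colour $i$, using the same edges for each $i$. Let $J_i$ be the new value of $J$. The value of $g$ is unchanged if $i=1$, and becomes the same $g'\le g$ if $i=0$ or $2$. We have $J\le\min(J_1,J_2)$. Also $J_0\le\max(J_1,J_2)$, since at most one of the two paths uses $y$. The Poisson differentiation formula [LP, Chapter 19] gives
$$\frac{d}{dp}\mathbb E[gJ]=\int\mathbb E\big[g(J_1-J)+g'(J_2-J_0)\big]\,\nu(dy).$$
The expression in brackets is at least $g'(J_1+J_2-J-J_0)\ge0$. ∎

Now add two vertices $x,y$ instead, and let $E=\{x\leftrightarrow y\}$. On $E$, call a Poisson vertex *pivotal* if its deletion separates $x$ from $y$. All self-avoiding paths from $x$ to $y$ visit the pivotal vertices in the same order $z_1,\dots,z_N$. Put $z_0=x$ and $z_{N+1}=y$. Call a pair $(z_i,z_{i+1})$ *$\delta$-weak* if its vertices are not adjacent and $\tau(z_i,z_{i+1})\le\delta$.

**Lemma 4.2.** *For decreasing $g$ and every integer $k\ge1$,*
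$$\mathbb E[g;\,E,\ N<k,\ \text{some pair is }\delta\text{-weak}]\le k^2\delta\;\mathbb E[g;E].$$

*Proof.* It suffices to prove, for all $i,j\ge0$, that
$$\mathbb E[g;\,E,\ N=i+j,\ (z_i,z_{i+1})\text{ is }\delta\text{-weak}]\le\delta\,\mathbb E[g;\,E,\ N\ge i+j].\tag{4.1}$$
On both sides, use the Mecke formula to integrate over $z=z_i$ and $z'=z_{N+1-j}$, which become added vertices. If $i=0$, then $z=x$ and there is no integral over $z$. The same applies to $z'$ if $j=0$.

Fix $z,z'$. Let $C$ and $C'$ be the clusters of $x$ and $y$ after deletion of $z$ and $z'$, with $C=\emptyset$ if $i=0$ and $C'=\emptyset$ if $j=0$. Let $\mathcal F$ be generated by the graph induced on $C\cup C'\cup\{z,z'\}$. Let $H\in\mathcal F$ be the event that:

- $C$ and $C'$ are disjoint, $z$ has no neighbour in $C'$, and $z'$ has no neighbour in $C$;
- if $i\ge1$, then $x$ is joined to $z$ in $C\cup\{z\}$ with exactly $i-1$ pivotal vertices;
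- if $j\ge1$, then $y$ is joined to $z'$ in $C'\cup\{z'\}$ with exactly $j-1$ pivotal vertices.

Given $\mathcal F$, the remaining vertices form a random connection model with intensity at most $\nu$, and their edges to $z,z'$ are unrevealed. Define $I$ and $I\circ I$ using these remaining vertices. Then
$$\{E,\ N\ge i+j,\ z_i=z,\ z_{N+1-j}=z'\}=H\cap\big(\{z,z'\text{ adjacent}\}\cup I\big).$$

Suppose in addition that $N=i+j$ and that $z,z'$ are not adjacent. Then no remaining vertex separates $z$ from $z'$, so $I\circ I$ occurs by Menger's theorem. Lemma 4.1 and monotonicity in the intensity give
$$\mathbb E[g;I\circ I\mid\mathcal F]\le\tau(z,z')\,\mathbb E[g;I\mid\mathcal F].$$
Multiply by $\mathbf 1_H$, take expectations, and integrate over the pairs with $\tau(z,z')\le\delta$. This proves (4.1). ∎

## 5. From crossings to two-point estimates

From now on $n$ is a large real parameter, and
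$$\varepsilon=(\log n)^{-3},\qquad W=n^{5d}.$$

**Lemma 5.1.** *Let $n$ be large, $v\ge1$, $n^2\le R\le n^3$ and $te^{2\varepsilon}\le T$. Suppose that*
$$a_{t,v}(R)>\eta_0\qquad\text{and}\qquad a_{t,W}(n)\le\eta_0 .$$
*Then there is a set $\Sigma\subset\{y:R(\log n)^{-31}\le|y|\le6R\}$ of volume at least $n$ with the following property. For each $y\in\Sigma$, at intensity $te^{2\varepsilon}$, the added vertices $(0,v)$ and $(y,v)$ are joined through vertices of mark at least $v$ with probability at least $(\log n)^{-11}$.*

*Proof.* Put $t'=te^{\varepsilon}$, $k=\lceil(\log n)^5\rceil$ and $s=R(\log n)^{-30}$. For $r\in[t,t']$, let $\zeta_r$ be the model at intensity $r$, restricted to $B_{3R}$ and to marks at least $v$. Couple these graphs by thinning $\zeta_{t'}$.

Let $G$ be the class of graphs that have no $s$-walk with at most $k+1$ terms and endpoints at distance at least $R/2$. This class is closed under deletion of vertices. Lemma 3.1 with $w=\infty$ and $\ell=s$ shows that $\zeta_{t'}\in G$ w.h.p., because $(R/s)^{1/5}>k+1$.

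*A polynomial lower bound.* By (2.1), with probability at least $\eta_0-o(1)$, the graph $\zeta_t$ has a path from $B_R$ to $B_{2R}^c$ with steps at most $R/20$. Follow this path from each end until it first reaches distance $R/10$ from that end. By Lemma 3.1, applied with $w=W$ and both small scales equal to $n$, w.h.p. every such segment contains a vertex of mark less than $W$. The two vertices obtained are at distance at least $R/2$.

For fixed $x,y$, define
$$f(r)=\mathbb P\big(x\leftrightarrow y\text{ in }\zeta_r^{x,y},\ \ \zeta_{t'}^{x,y}\in G\big),$$
where the superscript indicates added vertices. The measure of $B_{3R}\times[v,W)$ is polynomially bounded in $n$. The Mecke formula therefore yields $x,y$ with $|x-y|\ge R/2$ and $f(t)\ge n^{-C}$.

*Improving the bound.* Let $\tau$ be the function of Section 4 for $\zeta_{t'}$. Suppose that $\tau(z,z')\le1/(2k^2)$ whenever $|z-z'|>s$. The same then holds for every $\zeta_r$.

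Put $g=\mathbb P(\zeta_{t'}^{x,y}\in G\mid\zeta_r^{x,y})$. This is a decreasing function of $\zeta_r^{x,y}$, and it vanishes outside $G$. Russo's formula, applied conditionally on $\zeta_{t'}^{x,y}$, gives
$$rf'(r)=\mathbb E[gN;E],\qquad\text{while}\qquad f(r)=\mathbb E[g;E].$$
On $E\cap\{g>0,\ N<k\}$, the sequence $z_0,\dots,z_{N+1}$ cannot be an $s$-walk. So some consecutive pair is non-adjacent and at distance greater than $s$, and that pair is $1/(2k^2)$-weak. Lemma 4.2 gives $\mathbb E[g;E,N<k]\le f(r)/2$. Hence $rf'(r)\ge kf(r)/2$, and
$$f(t')\ge e^{k\varepsilon/2}n^{-C}>1,$$
which is impossible.

Thus there are $z,z'$ at a distance $\rho\in(s,6R]$ with $\tau(z,z')>1/(2k^2)\ge(\log n)^{-11}$. Lower their marks to $v$, then apply an isometry and a contraction by a factor in $[e^{-\varepsilon/d},1]$. The intensity grows by a factor of at most $e^\varepsilon$. So we may take $\Sigma=\{y:e^{-\varepsilon/d}\rho\le|y|\le\rho\}$, whose volume is at least $c\varepsilon s^d\ge n$. ∎

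## 6. A criterion for percolation in a slab

**Proposition 6.1.** *Fix $\beta\in(0,1)$, and let $n$ be large and $1\le v\le 1/u$. Let $\theta(r)$ be the probability, at intensity $t$, that the added vertex $(0,v)$ is joined to $B_r^c$. If*
$$a_{t,2v}(n^2)\le\eta_0\qquad\text{and}\qquad\theta(n^{5/2})\ge\delta:=(\log n)^{-23},$$
*then $t_{\rm slab}\le(1+\beta)^3t$.*

*Proof.* **Step 1: separated sets connect far.** Put $m=\lceil\delta^{-2}\rceil$ and $Q=4m^{5d+16}$. Consider the scales $n^2Q^i$ for $0\le i\le i_*:=\lfloor\log n/(2\log Q)\rfloor$. They are all at most $n^{5/2}$. So two consecutive ones, $r$ and $Qr$, satisfy
$$\theta(Qr)\ge\delta^{1/i_*}\theta(r)=(1-o(1))\theta(r).$$
Set $s=mr$ and $R=Qr/4$, so that $(R/s)^{1/5}=m^{d+3}$.

Let $S'$ be an $s$-separated set of $m$ added vertices of mark $v$. For $x\in S'$, define two events in the graph with only $x$ added:
$$E_x=\{x\leftrightarrow B(x,r)^c\text{ inside }B(x,s/3)\},\qquad F_x=\{x\leftrightarrow B(x,4R)^c\}.$$
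The events $E_x$ are independent. By (2.1), applied to edges longer than $s/4$,
$$\mathbb P(E_x)\ge\theta(r)-Cm^{-d}=(1-o(1))\theta(r).$$
Since $m\theta(r)\ge1/\delta\to\infty$, w.h.p. at least $m\theta(r)/2$ of the $E_x$ occur.

On the other hand, $\mathbb P(E_x\setminus F_x)\le\theta(r)-\theta(4R)=o(\theta(r))$. By Markov's inequality, w.h.p. fewer than $m\theta(r)/2$ of the events $E_x\setminus F_x$ occur. Hence w.h.p. some $F_x$ occurs, uniformly in $S'$.

**Step 2: steering.** A *seed at $x$* is an $s$-separated set of $m$ vertices in $B(x,R/m)$ with marks at most $v$. Partition $\mathbb R^d$ into a grid of cubes of side $s$. For a vertex set $C$, let $X_y(C)$ be the number of cubes containing a vertex of $C$ that lies in $B(y,R/10)$ and has mark at most $v$. Put $t_1=(1+\beta)^2t$.

*Claim.* Let $S$ be an added seed at $x$, and let $R/2\le|y-x|\le2R$. Let $C(S)$ be the union of the clusters of $S$ inside $B(x,3R)$ at intensity $t_1$. Then, uniformly in $S,x,y$,
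$$X_y(C(S))\ge cm^{d+3}\quad\text{w.h.p.}\tag{6.1}$$

To prove the claim, take $x=0$ and put $\sigma=(1+\pi/\log(m/8))^{-1}=1-o(1)$. Let $S'$ have the locations $\sigma^{-1}S$ and marks $v$, and let $y'=\sigma^{-1}y$. We first work at intensity $t$.

Choose an $R/100$-net $(y_i)$ of bounded size on the sphere of radius $|y'|$. By (2.1), w.h.p. the paths found in Step 1 have steps at most $R/100$ while they are in $B_{3R}$. So w.h.p. one of the increasing events
$$U_i=\{S'\leftrightarrow B(y_i,R/50)\text{ inside }B_{3R}\}$$
occurs. Harris' inequality gives $\prod_i\mathbb P(U_i^c)=o(1)$. Hence $\mathbb P(U_i)=1-o(1)$ for some deterministic $i$.

W.h.p. a path realizing this $U_i$ has a final segment in $B(y_i,R/10)$ whose endpoints are at distance at least $R/20$. By Lemma 3.1 with $w=2v$ and $\ell=n^2$, w.h.p. this segment contains $m^{d+3}$ vertices that are $s$-separated and have marks below $2v$.

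Now halve each mark in $[v,2v)$ of a Poisson vertex, independently with probability $\beta/2$. The resulting process is Poisson with intensity at most $(1+\beta)t$. No edge is lost, and w.h.p. at least $\beta m^{d+3}/4$ of the separated vertices have marks below $v$.

It remains to move $y_i$ to $y$. Choose a skew-symmetric matrix $J$ with $\|J\|\le\pi$ and $e^Jy_i=y'$. Let $h$ equal $0$ on $[0,2R/m]$, equal $1$ on $[R/4,\infty)$, and be affine in the logarithm of its argument in between. Define
$$\Phi(z)=\sigma\,e^{h(|z|)J}z .$$
This map rotates each centred sphere and then contracts by $\sigma$. It therefore multiplies the intensity by $\sigma^{-d}\le1+\beta$. It is $1$-Lipschitz, since
$$\|D\Phi(z)\|\le\sigma\big(1+\pi|z|h'(|z|)\big)\le1 .$$
It maps the locations of $S'$ to those of $S$, the ball $B_{3R}$ into itself, and $B(y_i,R/10)$ by a similarity onto $B(y,\sigma R/10)$. The separated vertices stay $\sigma s$-separated, so they meet at least $cm^{d+3}$ cubes. The deformation property now gives (6.1).

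**Step 3: sprinkling.** From now on, keep only the slab $\mathbb R^2\times[-5R,5R]^{d-2}$ and edges of length at most $6R$, and let $\bar\varphi$ refer to this truncated model. Let $\nu_0$ be $t_1$ times Lebesgue measure on its vertex space. Put $\gamma=\beta/121$. For $y\in R\mathbb Z^2\times\{0\}^{d-2}$, let $\nu_y$ be the restriction of $\nu_0$ to $B(y,5R)$.

Suppose that an exploration has produced a finite set $C$ with the following property.

$(*)$ Given the past, the other vertices present have no edge to $C$ and form a random connection model of intensity $\bar\varphi(C,\cdot)\nu$, for some $\nu\ge\nu_0$.

Suppose also that $C$ contains a seed $S$ at $x$, where $R/2\le|y-x|\le2R$. Add an independent Poisson process of intensity $\gamma\nu_y$, and let $C'$ be the set of vertices now connected to $C$.

If $C'$ is finite, it again satisfies $(*)$. Indeed, the new vertices not adjacent to $C$, together with the old remaining vertices, have intensity $\bar\varphi(C,\cdot)(\nu+\gamma\nu_y)$. We condition on the finitely many new neighbours of $C$ and apply the Markov property to their clusters.

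We claim that, for every measurable set $\mathcal T$ of marked points,
$$\mathbb P(C'\cap\mathcal T=\emptyset\mid\text{past})\le\mathbb P(C(S)\cap\mathcal T=\emptyset)^\gamma,\tag{6.2}$$
where $C(S)$ is computed in a fresh model as in Step 2.

We may assume that $C\cap\mathcal T=\emptyset$. Put $q=1-\bar\varphi(C,\cdot)$, and let $\zeta$ be a model of intensity $(1-q)\nu_y$. Call an added vertex $z$ *useful* if it lies in $\mathcal T$ or is joined to $\mathcal T$ through $\zeta$. Put
$$H=\int q(z)\,\mathbb P(z\text{ is useful}\mid\zeta)\,\nu_y(dz).$$
Add $C$ to a fresh model of intensity $\nu_y$. Its non-neighbours form a copy of $\zeta$, and its neighbours form an independent Poisson process of intensity $q\nu_y$. If no neighbour is useful, then $C$ is not joined to $\mathcal T$: otherwise the last neighbour of $C$ on a connecting path would be useful. Since $S\subset C$ and $B(x,3R)\subset B(y,5R)$, this shows that
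$$\mathbb Ee^{-H}\le\mathbb P(C(S)\cap\mathcal T=\emptyset).$$
In the exploration, the remaining graph contains a copy of $\zeta$, and the new neighbours of $C$ have intensity $\gamma q\nu_y$. So the left side of (6.2) is at most $\mathbb Ee^{-\gamma H}\le(\mathbb Ee^{-H})^\gamma$. This proves (6.2).

Select each cube independently with probability $p=m^{-d-2}$. Let $\mathcal T$ consist of the points of mark at most $v$ that lie in both $B(y,R/10)$ and a selected cube. Averaging (6.2), and using Jensen's inequality and (6.1), we obtain
$$\mathbb E\big[(1-p)^{X_y(C')}\mid\text{past}\big]\le\Big(\mathbb E(1-p)^{X_y(C(S))}\Big)^\gamma=o(1).$$
So $X_y(C')\ge m^{d+2}$ with conditional probability $1-o(1)$. In that case, $C'\cap B(y,R/10)$ has an $s$-separated subset of size at least $2^{-d}m^{d+2}$ with marks at most $v$. Cover $B(y,R/10)$ by $O(m^d)$ balls of radius $R/m$ centred in it. For large $n$, one of these balls contains a seed. Thus, with conditional probability $1-o(1)$, the set $C'$ contains a seed at a point of $B(y,R/10)$.

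**Step 4: exploration.** Start with intensity $\nu_0$, add a seed at $0$, and reveal the union $C$ of its clusters. Declare the site $0$ of $R\mathbb Z^2$ good. Repeatedly choose an unexamined site $y$ next to a good site, and perform Step 3 at $y$. Declare $y$ good if the enlarged set contains a seed at a point of $B(y,R/10)$. The seed used at each step is at a point $x$ with $0.9R\le|x-y|\le1.1R$, so Step 3 applies. If the explored set ever becomes infinite, declare all later sites good.

For large $n$, each step succeeds with conditional probability at least some fixed number above the critical value of site percolation on $\mathbb Z^2$. By the standard comparison [GM, Lemma 1], there are infinitely many good sites with positive probability. The explored set is then infinite.

Each point lies in at most $121$ of the balls $B(y,5R)$, so the total intensity used is at most $(1+\beta)t_1$. The initial seed consists of finitely many vertices of finite degree, so deleting it leaves an infinite cluster. Undoing the rescaling gives $t_{\rm slab}\le(1+\beta)^3t$. ∎

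## 7. Proof of Theorem A

Take $0<t_0<T<t_{\rm slab}$, and fix $\beta\in(0,1)$ with $(1+\beta)^3T<t_{\rm slab}$. We must show that $\mathbb P_{t_0}(A(R))\to0$.

**Proposition 7.1.** *For all large $n$, in every $u$-model, if $t\ge t_0$ and $t^+:=te^{1/\log n}\le T$, then*
$$a_{t,1}(n^3)>\eta_0\quad\Longrightarrow\quad a_{t^+,W}(n)>\eta_0 .$$

*Proof.* Suppose that $a_{t,1}(n^3)>\eta_0\ge a_{t^+,W}(n)$. Let $J=\lceil\log_2W\rceil$ and $\lambda_j=te^{2j\varepsilon}$. For large $n$ we have $\lambda_J\le t^+$. By Lemma 3.1,
$$a_{\lambda_0,1}(n^2)>\eta_0\qquad\text{and}\qquad a_{\lambda_J,2^J}(n^2)\le\eta_0 .$$
So there is $j<J$ such that, with $v=2^j$,
$$a_{\lambda_j,v}(n^2)>\eta_0\ge a_{\lambda_{j+1},2v}(n^2).$$
Apply Lemma 5.1 at intensity $\lambda_j$ twice: with mark $v$ and scale $n^2$, and with mark $1$ and scale $n^3$. Call the resulting sets $\Sigma$ and $\Sigma'$.

Work at intensity $\lambda_{j+1}$ and condition on the vertices with marks in $[1/2,1)$. With probability at least $1-2e^{-t_0n/2}$, one of them, $Y$, lies in $\Sigma$, and another, $Y'$, lies in the disjoint set $Y+\Sigma'$. Consider the connections $(0,v)\leftrightarrow Y$ and $Y\leftrightarrow Y'$ through marks at least $1$. By monotonicity in the marks, each has conditional probability at least $(\log n)^{-11}$.

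Since $|Y'|>n^{5/2}$, Harris' inequality gives $\theta(n^{5/2})\ge(\log n)^{-23}$. Proposition 6.1 at intensity $\lambda_{j+1}$ now yields $t_{\rm slab}\le(1+\beta)^3T$, a contradiction. ∎

**A uniform bound on the correlation length.** Return to the original model. Let $p_t(u,K)$ be the probability that $A(Ku^{-1/d})$ occurs using only marks at least $u$. It vanishes for $u\ge1$. Proposition 7.1 states that
$$p_t(u,n^3)>\eta_0\quad\Longrightarrow\quad p_{te^{1/\log n}}\big(n^{5d}u,(n^2)^3\big)>\eta_0 .$$
Suppose that $p_{t_0}(u,n^3)>\eta_0$ for some $u$ and some large $n$. Iterate the implication with $n,n^2,n^4,\dots$. The intensities stay below $t_0e^{2/\log n}\le T$, while the mark threshold eventually exceeds $1$. This is a contradiction.

Hence $\sup_up_{t_0}(u,K)\le\eta_0$ for all large $K$. Lemma 3.1 improves this to
$$\lim_{K\to\infty}\ \sup_{u}\ p_{t_0}(u,K)=0.\tag{7.1}$$

**Restoring the heavy vertices.** Work at intensity $t_0$. Let $A'(R)$ be the event that $A(R)$ occurs using only vertices in $B_{3R}\setminus B_{R/2}$. Fix $K_0$ with $\sup_up_{t_0}(u,K_0)\le1/2$.

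With probability at least $\exp(-t_0|B_3|K_0^d)$, the ball $B_{3R}$ contains no vertex of mark below $(K_0/R)^d$. This event is independent of the graph on the larger marks. So there is $q>0$ with $\mathbb P(A'(R))\le1-q$ for all $R$.

Fix $k$. The events $A'(10^{-j}R)$, $1\le j\le k$, are independent. Outside $L(R,10^{-k}R/2)$, a path from $B_{10^{-k}R}$ to $B_{R/2}^c$ implies all of them. By Lemma 2.1,
$$\limsup_{R\to\infty}\mathbb P\big(B_{10^{-k}R}\leftrightarrow B_{R/2}^c\big)\le(1-q)^k.\tag{7.2}$$

Finally, fix $K$ and suppose that $A(R)$ occurs but $L(3R,10^{-k}R)$ does not. Take a self-avoiding crossing path inside $B_{3R}$. Either all its marks are at least $(K/R)^d$, or it has a vertex $x$ of smaller mark. In the second case, one end of the path is at distance greater than $R/2$ from $x$. So the graph with $x$ deleted has a path from $B(x,10^{-k}R)$ to $B(x,R/2)^c$. The Mecke formula and (7.2) give
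$$\limsup_{R\to\infty}\mathbb P(A(R))\le\sup_up_{t_0}(u,K)+t_0|B_3|K^d(1-q)^k .$$
Let $k\to\infty$ and then $K\to\infty$, using (7.1). We obtain $\mathbb P_{t_0}(A(R))\to0$ for every $t_0<t_{\rm slab}$. Thus $t_{\rm slab}\le\hat t_c$, and Theorem A is proved. ∎

## 8. Proof of Corollary B

Consider an edge longer than $R$ with an endpoint in $B_{40R}$. The larger of its two balls has radius $r>R/2$ and centre in $B_{82r}$. Hence
$$\mathbb P_t(L(40R,R))\le t\,|B_{82}|\int_{(R/2,\infty)}r^d\,d\mu.\tag{8.1}$$
So (NL) holds and Theorem A applies.

**Part 1.** With probability tending to $1$, every ball meeting $B_{2R}$ has radius at most $R/10$. An occupied crossing then gives a path in $\xi_t$ that starts in $B_{1.1R}$ and has endpoints at distance at least $0.8R$. This implies one of boundedly many translates of $A(R/4)$.

**Part 2.** Gouéré and Théret [GT, Theorem 2 and Section 2] proved the following. If $\int r^{d+s}\,d\mu=\infty$, the three moments are infinite for all $t>0$. If $\int r^{d+s}\,d\mu<\infty$, they are finite whenever the crossing probability in Part 1 tends to $0$. Part 1 therefore gives the claim.

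**Part 3.** The function $r^d$ is uniformly integrable under the $\mu_k$. Their quantile functions $r_k$ converge to that of $\mu$ at its continuity points in $(0,1)$.

Let $t<t_c(\mu)$. Choose $R_0$ so that $\mathbb P^\mu_t(A(R_0))\le\eta_0/4$ and the bound (8.1) for $\mu_k$ is at most $\eta_0/4$, for all large $k$ and all $R\ge R_0$. Built on the same marked points, the graphs in $B_{3R_0}$ converge almost surely, because tangencies have probability zero. Thus $\mathbb P_t^{\mu_k}(A(R_0))\le\eta_0$ for large $k$, and (3.2) gives $t_c(\mu_k)\ge t$.

Now let $t>t_c(\mu)$. By Theorem A, the vertices with marks at least some $u_0>0$ percolate. Fix $\sigma\in(0,1)$. Choose finitely many continuity points of the quantile function $r$ so that each interval $[\sigma u,u]$ with $u\in[u_0,1]$ contains one. By monotonicity, $r_k(\sigma u)\ge\sigma r(u)$ on $[u_0,1]$ for large $k$. The map $(x,u)\mapsto(\sigma x,\sigma u)$ then shows that $t_c(\mu_k)\le\sigma^{-d-1}t$. ∎

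## 9. Proof of Theorem C

We may assume that $\omega\ge1$. Write $\omega_x$ for its value at the mark of $x$. Fix $t>0$ and consider the cubes $Q_a=\ell(a+[0,1)^d)$, $a\in\mathbb Z^d$. Constants $C$ in this section do not depend on $\ell$.

For a vertex set $S$, put
$$Y_a(S)=\ell^{-d/2}\Big(\sum_{x\in S\cap Q_a}\omega_x^\alpha\Big)^{1/\alpha},\qquad Y_a=Y_a(\xi_t),\qquad\kappa^2=\mathbb EY_0^2 .$$
Split the sum according to whether $\omega_x\le M$. Subadditivity and concavity of $y\mapsto y^{2/\alpha}$ give
$$\kappa^2\le M^2\ell^{-d}(t\ell^d)^{2/\alpha}+t\int_0^1\omega^2\mathbf 1\{\omega>M\}\,du .$$
Hence $\kappa\to0$ as $\ell\to\infty$.

Call an edge between $Q_a$ and $Q_b$ *short* if $|a-b|_\infty\le1$, and *long* otherwise. Given the vertices, the probability of a long edge from $S\cap Q_a$ to the Poisson vertices in $Q_b$ is at most
$$\min\big\{1,\,(CY_a(S)Y_b\,|a-b|^{-d})^\alpha\big\}.\tag{9.1}$$
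Also, for all $y\ge0$,
$$\sum_{b\ne0}\min\{1,(y|b|^{-d})^\alpha\}\le Cy.\tag{9.2}$$
The $Y_b$ are i.i.d., so a long edge leaves $Q_0$ with probability at most $C\kappa^2\to0$. This proves (NL).

Now let $t<t_c$. Call $Q_a$ *bad* if a path of short edges joins it to a cube $Q_b$ with $|a-b|_\infty=2$. These events have a range of dependence that is bounded uniformly in $\ell$. By Theorem A, their probability tends to $0$ as $\ell\to\infty$. Counting paths of bad cubes shows that, for large $\ell$,
$$\mathbb P(Q_a\leftrightarrow Q_b\text{ by short edges})\le Ce^{-|a-b|_\infty}.\tag{9.3}$$

For a finite set $S$, define the monotone subadditive function
$$\Psi(S)=\sum_{a:\,S\cap Q_a\ne\emptyset}\big(\kappa+Y_a(S)\big).$$
Add $S$ to the model. Let $S^{\rm sh}$ consist of $S$ and all vertices joined to $S$ by paths of short edges. Let $S^{\rm lo}$ be the set of Poisson vertices with a long edge to $S$.

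Every vertex of $S^{\rm sh}\setminus S$ is joined by short edges in $\xi_t$ to a cube that meets $S$ or neighbours one that does. By Cauchy–Schwarz and (9.3),
$$\mathbb E\Psi(S^{\rm sh})\le\Psi(S)+C\kappa\,\#\{a:S\cap Q_a\neq\emptyset\}\le C\Psi(S).$$
By (9.1) and (9.2),
$$\mathbb E\Psi(S^{\rm lo})\le C\sum_aY_a(S)\,\mathbb E[(\kappa+Y_0)Y_0]\le C\kappa^2\Psi(S).$$
The same two computations, with $\kappa+Y_b$ replaced by the number of Poisson vertices in $Q_b$, give
$$\mathbb E|S^{\rm sh}\setminus S|+\mathbb E|S^{\rm lo}|\le C_\ell\Psi(S).$$

Explore the cluster of $(0,u)$ by applying these two operations alternately, each time among the unexplored vertices. By the Markov property and Poisson thinning, the unexplored vertices always form a model of intensity at most $t$. So the three bounds hold conditionally at every stage.

Each round multiplies the expectation of $\Psi$ by at most $C\kappa^2$, which is below $1/2$ for a suitably large fixed $\ell$. Summing over the rounds bounds the mean cluster size by $C'_\ell\,\omega(u)$. Integrating over $u$ gives $\bar c(t)<\infty$. ∎

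## 10. Proof of Theorem D

The construction is hierarchical, in the spirit of the canopy-tree examples in [BPT].

Fix a small $\epsilon=\epsilon(d)\in(0,1)$, and put $\epsilon_k=2^{-k}\epsilon$ and $q_k=\epsilon_k/8$. Fix an integer $b\ge2$ with $b^{dk^2}q_{k-1}\ge32$ for all $k\ge1$. Define
$$\ell_0=\epsilon^{1/d},\quad\ell_k=b^{k^2}\ell_{k-1},\qquad u_k=\epsilon_k\ell_k^{-d},\qquad V_0=1,\quad V_k=\tfrac14b^{dk^2}q_{k-1}V_{k-1}.$$
Then $u_0=1$ and $u_{k+1}\le u_k/2$. Moreover,
$$\ell_k^d\ge\epsilon e^{ck^3},\qquad V_k=\ell_k^d\,e^{O(k^2)}\qquad(k\ge1).\tag{10.1}$$
A vertex has *type $k$* if its mark lies in $(u_{k+1},u_k]$. With $\max\emptyset=0$, let
$$\varphi(s,u,v)=\max\big\{1/V_{k-1}:\ k\ge1,\ \min(u,v)\le u_k,\ s\le\sqrt d\,\ell_k\big\}.$$
This function is symmetric in $u,v$ and non-increasing in each argument.

*No percolation at intensity $2$.* The graph is contained in the Boolean model in which type $k$ has radius $\sqrt d\,\ell_k$. The $d$-th moment of this radius is at most $2d^{d/2}\epsilon$. By (8.1), condition (NL) holds, and for small $\epsilon$ we have $\mathbb P_2(L(40R,R))\le\eta_0/2$ for all $R$. Also $\mathbb P_2(A(R_0))\le2|B_{R_0}|\le\eta_0$ for small $R_0$. By (3.2), $t_c\ge2$.

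*All moments are finite.* If the larger of the two types is $k$, then (10.1) gives
$$d_\varphi(u,v)\le C\sum_{j=1}^k\ell_j^d/V_{j-1}\le e^{O(k^2)}.$$
The set of such pairs has measure at most $2u_k\le2e^{-ck^3}$. So $d_\varphi\in L^p$ for every $p<\infty$. The path-counting bound $t_T^{(1)}\ge\|d_\varphi\|_{L^2}^{-1}$ of [CL, Section 8.1] gives $t_T^{(1)}>0$.

*Infinite mean at intensity $1$.* Use nested grids of sides $\ell_k$. Call a cube of side $\ell_k$ *good* if its vertices of types at most $k$ contain a connected set of size at least $V_k$. We show by induction that this has probability at least $q_k$.

The cube contains a vertex $x$ of type $k$ with probability at least $\epsilon_k/4$, which settles $k=0$. For $k\ge1$, condition on such an $x$. Independently, each of the $b^{dk^2}$ subcubes is good and has its connected set adjacent to $x$ with probability at least $(1-e^{-1})q_{k-1}\ge q_{k-1}/2$. By Chebyshev's inequality, with probability at least $1/2$ this happens for at least $b^{dk^2}q_{k-1}/4$ subcubes. The cube is then good, which completes the induction.

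Sum the cluster sizes over the vertices in a cube of side $\ell_k$. The Mecke formula gives $\bar c(1)\ge q_kV_k^2\ell_k^{-d}$, which tends to infinity by (10.1). Hence $0<t_T^{(1)}\le1<2\le t_c$. ∎
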